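\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\s{\sigma}
\def\t{\tau}
\def\k{\kappa}
\def\l{\lambda}
\def\e{\epsilon}
\def\FF{\mathbb F}
\def\ZZ{\mathbb Z}
\def\BB{\mathbb B}
\def\bG{\mathbf G}
\def\cc{\mathcal C}
\def\cg{\mathcal G}
\def\cj{\mathcal J}
\def\co{\mathcal O}
\def\cv{\mathcal V}
\def\cw{\mathcal W}
\def\ho{\hat{\mathcal O}}
\def\fD{\mathfrak D}
\def\fZ{\mathfrak Z}
\def\fh{\mathfrak h}
\def\fu{\mathfrak u}
\def\fm{\mathfrak m}
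\def\tU{\tilde U}
\def\tH{\tilde H}
\def\tZ{\tilde Z}
\def\hot{\mathbin{\hat\otimes}}
\def\perf{\mathrm{perf}}

\begin{document}

\title[Tate-linear conjecture for shtukas]{Tate-linear conjecture on central leaves of moduli stacks of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the function field analogue of Chai's Tate-linear conjecture for every reductive group, every level and every Newton stratum. An irreducible subvariety of a central leaf in a moduli stack of $G$-shtukas is special if and only if it is linear in Serre--Tate coordinates at one point. When the slopes are prime to $p$, we also prove an Ax--Lindemann theorem: the Zariski closure of any linear formal subvariety is special. Along the way, we determine the Zariski closure of the Serre--Tate coordinate, at each leg, of any family in a leaf.
\end{abstract}

\maketitle

\section*{Introduction}

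\subsection{} This paper concerns the special fibers of moduli stacks of shtukas, the function field counterparts of Shimura varieties. A Newton stratum of such a fiber extends in two directions (see \cite{Ne} and \cite{HK}):

\begin{itemize}
\item along isogeny classes, which at parahoric level are uniformized by the unions $X(\mu,b)_J$ of affine Deligne--Lusztig varieties;
\item along central leaves, on which the local shtuka is constant.
\end{itemize}

The first direction belongs to the local theory, and He's proof of the Kottwitz--Rapoport conjecture \cite{He} decides when $X(\mu,b)_J$ is nonempty. The second direction is global, and it carries the special subvarieties. We show that these can be recognized in the formal neighborhood of a single point, in terms of the local datum $b$ alone.

\subsection{} Let $G$ be a connected reductive group over a global function field of characteristic $p$, and let $\cc$ be a central leaf in a moduli stack of $G$-shtukas. It has two classes of distinguished subvarieties, both defined in \S\ref{defs}.

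The \emph{special} subvarieties are the components of the loci where a tensor construction acquires a subshtuka. They play the role of Hodge loci. Examples are the loci with extra endomorphisms and the loci of reducible shtukas.

The \emph{linear} subvarieties are formal. Let $x \in \cc$ have local Frobenius $b\s$, and let $U$ be the unipotent group on which $\Ad(b)\s$ has negative slopes. Serre--Tate theory identifies the completion of $\cc$ at $x$, up to perfection, with a formal group $\tU$ built from $U$. The linear subvarieties are those given by Frobenius-stable algebraic subgroups of $U$, one at each leg.

\begin{thmA}
An irreducible closed subvariety of $\cc$ is special if and only if one of its formal branches at one point is linear. In this case all its branches at all points are linear.
\end{thmA}

There is no restriction on $G$, on $p$, on the level or on the Newton point.

Linear subvarieties vary in continuous families, and most of them are not algebraic. To describe their Zariski closures we need a condition on the slopes.

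\smallskip
$(\dagger)$ \emph{At each leg, some positive rational multiple of the Newton point is a cocharacter whose nonzero weights on $\Lie G$ are prime to $p$.}
\smallskip

For a given root datum and given Newton points, this excludes finitely many $p$. It excludes none if the Newton points are proportional to minuscule or central cocharacters, as on all strata of Drinfeld modular varieties.

\begin{thmB}
Assume $(\dagger)$.

(1) The Zariski closure of any linear formal subvariety is special.

(2) In any closed subvariety of $\cc$, the positive-dimensional special subvarieties fill out a Zariski closed set of closed points.
\end{thmB}

We do not prove Theorem B without $(\dagger)$. Our method is specific to equal characteristic and gives nothing for Shimura varieties.

\subsection{} For Shimura varieties in characteristic zero, the description of special subvarieties by linearity at an ordinary point is due to Noot \cite{No} and Moonen \cite{Mo}. Chai \cite{Ch1} conjectured the same description inside the ordinary locus in characteristic $p$. Jiang \cite{Ji} formulated the corresponding Ax--Lindemann statement, related both to a Mumford--Tate conjecture in characteristic $p$, and treated products of orthogonal Shimura varieties. Linear subvarieties of non-ordinary leaves were introduced by Chai and Oort and by D'Addezio and van Hoften; see \cite{DvH}. The group $\tU$ is modeled on the one of Caraiani and Scholze \cite{CS}.

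Related questions on generic fibers are studied by Breuer \cite{Br} for Drinfeld modular varieties and by Howe and Klevdal \cite{HoK} for local Shimura varieties.

\subsection{} The proofs rest on three ingredients:

\begin{itemize}
\item a transcendence theorem for the Serre--Tate coordinate;
\item rigidity of formal subvarieties under the Newton cocharacter;
\item Hecke correspondences that fix a given point.
\end{itemize}

The first one (Theorem \ref{dense}) has the following consequence.

\begin{thmC}
The smallest linear formal subvariety containing a given branch of an algebraic subvariety of $\cc$ is a branch of a special subvariety.
\end{thmC}

Its counterpart for $F$-isocrystals is the parabolicity theorem of D'Addezio \cite{DA}, in the local form given in \cite{DvH}. As in de Jong's work \cite{dJ2}, we use the reverse slope filtration, which exists only over the perfection of the base. The new point is that its first step has a generator whose Laurent coefficients have uniformly bounded poles. A splitting of Frobenius then produces a section with only finitely many distinct coefficients. Such a section is controlled by global subshtukas.

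\subsection{} The other two ingredients are needed only for Theorem B. The use of stabilizers is Chai's local stabilizer principle. The passage to a limit along powers of Frobenius in \S\ref{step1} is adapted from Chai's rigidity theorem \cite{Ch2}, which Chai and Oort extended to non-commutative groups. We need rigidity only for Zariski dense germs, and in that case we give a short direct proof.

\section{Preliminaries}

\subsection{} Let $X$ be a smooth projective geometrically connected curve over $\FF_q$ with function field $F$, and let $k$ be an algebraic closure of $\FF_q$. Let $\cg$ be a smooth affine group scheme over $X$ with connected fibers and reductive generic fiber $G$. Let $S$ be a finite nonempty set of closed points of $X$.

A \emph{shtuka} over a $k$-scheme $Y$ is a $\cg$-torsor $\mathcal E$ on $X\times Y$ with an isomorphism $\varphi:\s^*\mathcal E\to\mathcal E$ over $(X- S)\times Y$. Here $\s$ is the $q$-Frobenius of $Y$. We fix an arbitrary bound on the poles of $\varphi^{\pm1}$ in a faithful representation. The bounded shtukas form a Deligne--Mumford stack $\Sht$, locally of finite type over $k$ \cite[Theorem 3.15]{AH2}. A subvariety means a reduced substack.

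Choose $t\in F$ that is a uniformizer at every $v\in S$. Put $E=\FF_q((t))$, $L=k((t))$ and $F_S=\prod_{v\in S}F_v$. Let $O_S$ be the ring of integers of $F_S$ and let $\bG$ be the Weil restriction of $\cg$ from $O_S$ to $\FF_q[[t]]$. Then
$$\bG_L=\prod_{i\in S(k)}G_i,$$
where $G_i$ is obtained from $G$ by Laurent expansion at the geometric point $i$. Completing a shtuka along $S$ gives its \emph{local shtuka}.

\subsection{}\label{leaf} Fix $x\in\Sht(k)$ and trivialize its torsor along $S$. Then $\varphi$ becomes $b\s$ with $b\in\bG(L)$. Put $\Phi=\Ad(b)\circ\s$, $J_b=\bG(L)^\Phi$ and $J_b^0=J_b\cap\bG(k[[t]])$. The \emph{central leaf} $\cc$ consists of the geometric points whose local shtuka is isomorphic to that of $x$.

We use the following theorem (\cite[Theorem I.2.1]{FS}; see also \cite{HK} for normal bases). Given a $\bG$-isocrystal on a perfect $k$-scheme, the locus where it is geometrically isomorphic to $b\s$ is locally closed. On this locus, its isomorphisms with the constant isocrystal $b\s$ form a pro-\'etale $J_b$-torsor.

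A local shtuka defines a map from this torsor to the affine Grassmannian of $\bG$. The leaf is the locus where this map lands in the $J_b$-orbit of the origin, and this orbit meets every bounded subset in a finite set. Therefore:

(a) \emph{$\cc$ is locally closed. Over a perfect scheme mapping to $\cc$, the isomorphisms of the local shtuka with the constant one form a torsor under the profinite group $J_b^0$.}

\subsection{}\label{torus} Choose $\k=\FF_{q^r}$ over which $x$, its trivialization and the points of $S(k)$ are defined. We enlarge $\k$ whenever needed. Put $Q=q^r$, $\t=\s^r$ and $F_\k=F\otimes\k$. Let $G_x$ be the automorphism group of the generic fiber of the torsor of $x$, a form of $G$ over $F_\k$. For a representation $V$ of $G$, let $V_x$ be the corresponding representation of $G_x$.

The $r$-th iterate of $\varphi$ is an element $\g\in G_x(F_\k)$, and $(b\s)^r=\g\t$. After enlarging $\k$, the Zariski closure of $\g^\ZZ$ is a torus. By means of $\varphi$ it descends to a torus $T$ over $F$, and $T(F_S)\subset J_b$.

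The Newton point $\nu$ of $b$ is given by the fractional cocharacters $\nu_v$ of $T_{F_v}$ with $\langle\chi,\nu_v\rangle=v(\chi(\g))/r$. We may assume that $r\nu$ is integral. Then
$$\g=(r\nu)(t)\,\g_0,$$
with $\g_0$ in the maximal compact subgroup of $T(F_S)$. Let $\l_v$ be the primitive integral positive multiple of $\nu_v$, or zero if $\nu_v=0$. We obtain $\l:F_S^\times\to T(F_S)$. Condition $(\dagger)$ says that the nonzero weights of each $\l_v$ on $\Lie G$ are prime to $p$.

Let $U=\prod_iU_i\subset\bG_L$ be the unipotent subgroup whose Lie algebra $\fu$ is the part of negative $\nu$-weight. Write $\fu=\bigoplus_{a>0}\fu_a$, where $\Phi$ has slope $-a$ on $\fu_a$.

\subsection{}\label{ST} Let $\co$ be the strict henselization of $\Sht$ at $x$, with maximal ideal $\fm$ and completion $\ho$. Put $\fD=\Spec\ho$. A \emph{branch} of a subvariety at $x$ is a reduced irreducible component of its inverse image in $\fD$.

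We recall the Serre--Tate theorem \cite[Theorem 5.10]{AH1}. Let $A$ be a local $k$-algebra with residue field $k$ and nil maximal ideal. A deformation of $x$ over $A$ is defined over an Artinian subring, on which a power of Frobenius factors through $k$. So over $X-S$ there is a unique isomorphism $\iota$ onto the constant deformation that lifts the identity. In a trivialization along $S$ lifting that of $x$, the map $\iota$ is an element $g\in\bG(A((t)))$, and $\varphi=g^{-1}b\s(g)$. By Beauville--Laszlo gluing, the deformations correspond in this way to the cosets $g\bG(A[[t]])$ that lift the origin and for which $g^{-1}b\s(g)$ satisfies the bound.

In particular $J_b^0$ acts continuously on $\fD$ by left multiplication. We need two facts on the global elements of $J_b^0$.

(a) \emph{The action of $\delta\in T(F)\cap J_b^0$ comes from an automorphism of $\co$.}

Indeed, $\delta$ is an automorphism of $x$ away from a finite set of places disjoint from $S$. At these places the local shtukas over $\co$ are \'etale, hence constant. Modifying them by $\delta$ gives the automorphism.

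(b) \emph{The closure of $T(F)\cap J_b^0$ in $T(F_S)$ is open.}

Indeed, the norm from a splitting field is a smooth surjection onto $T$ from a torus with weak approximation.

\subsection{}\label{rings} The letters $R,R'$ denote completed perfect power series rings $k[[z_1^{1/p^\infty},\dots,z_d^{1/p^\infty}]]$, and homomorphisms are continuous and $k$-linear. We define the degree $|\a|$ of a monomial $z^\a$ by giving the variables positive weights that are linearly independent over $\mathbb Q$. Let $I_j$ be the ideal of series whose terms have degree $\ge j$. A reduced closed subscheme of $\fD$ is determined by its points in these rings, since it is determined by its formal arcs.

Put
$$\BB=\BB(R)=\varprojlim_j\,(R/I_j)((t)),$$
with the limit of the $t$-adic topologies. Its elements are the series $\sum_\a y_\a z^\a$ with $y_\a\in L$ such that, for all $j$ and $N$, only finitely many $\a$ satisfy $|\a|<j$ and $y_\a\notin t^Nk[[t]]$. We call the $y_\a$ the \emph{coefficients}.

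The infimum of the degrees of the terms is a valuation on $\BB$, because on $R((t))$ it is a limit of Gauss valuations. So $\BB$ is a domain. For a finite extension $L'=k((t'))$ of $L$, the ring $\BB\otimes_LL'$ is of the same kind. Hence the Zariski closure of a $\BB$-point of an $L$-variety is geometrically integral. Comparing coefficients shows that $\BB(R)\otimes_L\BB(R')\to\BB(R\hot R')$ is injective.

Let $\tU(R)$ be the group of $\Phi$-fixed elements of $U(\BB)$ with constant term $1$. We use the same notation for $\Phi$-stable subgroups of $U$ and of $\fu$. By \S\ref{ST}, the coset of $u\in\tU(R)$ is an $R$-point $\Theta(u)$ of $\fD$. Its local shtuka is constant, so it lies in $\cc$. For $f\in\ho$ we write $f(u)\in R$ for the value of $f$ at $\Theta(u)$.

\subsection{}\label{defs} A \emph{$\Phi$-subgroup} is a $\Phi$-stable subgroup $H=\prod_iH_i$ of $U$ with each $H_i\subset U_i$ closed, smooth and connected. Its ideal is $\Phi$-stable, hence graded by slopes. So $\l(F_S^\times)$ normalizes $H$. Let $\fD_H\subset\fD$ be the smallest closed subscheme containing $\Theta(\tH(R))$ for all $R$. The subschemes $\fD_H$ are called \emph{linear}.

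Let $V$ be a representation of $\cg$ on a vector bundle and let $n\ge1$. Let $\cc^{V,n}$ classify the points of $\cc$ together with a subbundle of $\mathcal E\times^\cg V$ that is preserved by $\varphi^n$ away from $S$. It is locally closed in a relative Quot scheme. A \emph{special subvariety} is the closure in $\cc$ of the image of an irreducible component of some $\cc^{V,n}$.

Theorems A and B are contained in the following statement.

\begin{thm}\label{main}
(1) All branches of a special subvariety are linear. An irreducible closed subvariety of $\cc$ with a linear branch is special.

Assume $(\dagger)$ in the remaining parts.

(2) Let $Z\subset\cc$ be an irreducible closed subvariety. If a branch of $Z$ at $x$ is stable under $\l(\Gamma)$ for a small open subgroup $\Gamma\subset O_S^\times$, then $Z$ is special.

(3) For every $\Phi$-subgroup $H$, the Zariski closure of $\fD_H$ in $\cc$ is special.

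(4) Let $Z\subset\cc$ be closed. The $k$-points lying on a positive-dimensional special subvariety contained in $Z$ form a closed subset of $Z(k)$.
\end{thm}

\section{The map $\Theta:\tU\to\fD$}

\subsection{} We begin with the points of the leaf and of its linear subvarieties.

\begin{lem}\label{points}
(1) $\Theta$ is a bijection from $\tU(R)$ onto the set of $R$-points of $\fD$ that lie in $\cc$.

(2) $\Theta(u)$ lies in $\fD_H$ if and only if $u\in\tH(R)$.
\end{lem}

\begin{proof}
Let $\sum_{\a\ne0}y_\a z^\a$ be a $\Phi$-fixed series with coefficients in an isocrystal. Then $y_{q^n\a}=\Phi^ny_\a$ for $n\in\ZZ$. These tend to $0$ as $n\to-\infty$, so $y_\a$ lies in the part of negative slope. Letting $n\to+\infty$, we see that

(a) \emph{if the coefficients are bounded, they all vanish.}

(1) Consider an $R$-point in $\cc$, given by $g\in\bG(\BB)$. As $R$ is strictly henselian, \S\ref{leaf}(a) gives a unique $h\in\bG(R[[t]])$ lifting $1$ with $h^{-1}\varphi\s(h)=b$. Then
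$$u=gh$$
is $\Phi$-fixed with constant term $1$. In a faithful representation, $u-1$ has negative slopes. Hence $u\in\tU(R)$, and the point is $\Theta(u)$. By (a), $\tU(R)\cap\bG(R[[t]])$ is trivial, so $u$ is unique.

(2) Since $H$ is unipotent, Chevalley's theorem gives a representation $\Lambda$ of $\bG$ over $\FF_q[[t]]$ such that $H$ is the pointwise stabilizer of $W=(\Lambda\otimes L)^H$. The space $W$ is $b\s$-stable. The condition that $g^{-1}$ sends the integral vectors of $W$ to integral vectors is closed on $\fD$, and it holds on $\fD_H$. If $\Theta(u)$ satisfies it, then $(u^{-1}-1)|_W$ has bounded coefficients. So it vanishes by (a).
\end{proof}

We call $u=gh$ the \emph{Serre--Tate coordinate} of the point.

\subsection{}\label{generic} A set of points of $\tU$, over varying rings $R$, is \emph{directed} if any two members are images of a third under ring homomorphisms. Each member defines a prime ideal of $\ho$ and a prime ideal of $L[U]$. These rings have finite dimension, so a directed set has a \emph{generic} member, for which both primes are the smallest.

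The points of a subgroup functor are directed: use $u(z)u'(z')$ in independent variables. For the same reason, so are the products $u_1\cdots u_m$ with $u_j$ in given subgroup functors. The Zariski closure in $U$ of a subgroup functor is a smooth connected subgroup, by \S\ref{rings}.

\subsection{} We now show that the special loci are linear.

\begin{lem}\label{constant}
Let $u=gh\in\tU(R)$ and $i\in S(k)$. Let $V$ be a representation of $G$ and let $\cw\subset V\otimes R((t))$ be a submodule at $i$ that is mapped into itself by a power of $\varphi$. Suppose that $g_i\cw\subset W\otimes\BB$ for a subspace $W\subset V_L$ whose dimension is the rank of $\cw$. Then $u_i$ stabilizes $W$.
\end{lem}

\begin{proof}
Over an algebraic closure of the fraction field of $R$, the module $h_i^{-1}\cw$ spans a subobject of a constant isocrystal. By the Dieudonn\'e--Manin theorem, it comes from a subspace $W'\subset V_L$. Then $u_i(W'\otimes\BB)=W\otimes\BB$. Taking constant terms gives $W'=W$.
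\end{proof}

\begin{prop}\label{special}
Consider a $k$-point of $\cc^{V,n}$ over $x$, and let $W$ be the generic fiber of its subbundle. The reduced completion of $\cc^{V,n}$ at this point maps isomorphically onto $\fD_H$, for a $\Phi$-subgroup $H$ such that
$$\tH(R)=\{u\in\tU(R);\ u_i\text{ stabilizes }W\text{ for all }i\}.$$
In particular, $\fD_H$ is a branch of a special subvariety.
\end{prop}

\begin{proof}
Over an Artinian base, $\iota$ is given by a large power of $\varphi$. So it carries any $\varphi^n$-stable lift of the subbundle to the constant one. Hence the lift is unique if it exists, and the completion is a closed subscheme of $\fD$.

By Lemma \ref{constant}, the coordinate of any of its $R$-points stabilizes $W$. Conversely, let $u$ stabilize $W$. The torsor of $\Theta(u)$ is glued along $u$ from two constant torsors, so the two constant subbundles glue as well.

Let $H$ be the Zariski closure of the group of these $u$. It is smooth, connected and $\Phi$-stable. It is normalized by $\l(F_S^\times)$, since $\nu$ preserves subisocrystals. So we may contract the factors $U_i$ separately, and $H$ is the product of its projections. Finally, $\fD_H$ is irreducible by \S\ref{generic}, and $\cc^{V,n}\to\cc$ is unramified. This gives the last assertion.
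\end{proof}

\section{Zariski closure of the Serre--Tate coordinate}

\subsection{}\label{family} Let $Y$ be a smooth connected $k$-variety with a map to $\cc$, and let $o\in Y(k)$ map to $x$. Choose \'etale coordinates $z_1,\dots,z_d$ vanishing at $o$. The completion of $Y$ at $o$ has a Serre--Tate coordinate $u=gh\in\tU(R)$. Here $g\in\bG(L[[z]])$ involves only integral powers of $z$. The goal of this section is

\begin{thm}\label{dense}
After enlarging $\k$, there are a representation $V$ of $G$ and a $\g$-stable subspace $W\subset V_x$ with the following property. For every $i$, the Zariski closure of $u_i$ is the reduced stabilizer of $W$ in $U_i$.
\end{thm}

We may assume that $Y=\Spec(A\otimes_\k k)$ and that all the data are defined over $\k$. We also shrink $Y$ around $o$ as in Proposition \ref{poles}.

\subsection{}\label{invariant} A representation $V$ of $G$ gives a projective module $\cv$ over $A\otimes_\k F_\k$ with a $\t$-semilinear map $\psi=\varphi^r$. Call a submodule $\cw\subset\cv$ \emph{invariant} if $\psi(\cw)$ generates $\cw$. Its image $\cw(o)\subset V_x$ is then $\g$-stable.

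Since Frobenius is flat on $A$, the image under $\psi$ of a saturated submodule generates a saturated submodule of the same rank. So a saturated submodule with $\psi(\cw)\subset\cw$ is invariant. The same holds with $F_\k$ replaced by a finitely generated $F_\k$-algebra that is a domain.

Let $\cw$ be invariant. Modulo any fixed power of $(z)$, we have $\iota(\psi^nw)=\g^nw(o)$ for large $n$. Hence $\iota(\cw)\subset\cw(o)[[z]]$, and $\cw$ has rank $\dim\cw(o)$. By Lemma \ref{constant},

(a) \emph{each $u_i$ stabilizes $\cw(o)$.}

Let $M\subset G_x$ be the common stabilizer of the $\cw(o)$, for all $V$ and all invariant $\cw$. Finitely many of them suffice. Taking their direct sum, we write $M$ as the stabilizer of a single $\g$-stable subspace. It remains to prove that $u_i$ is Zariski dense in $M\cap U_i$.

\subsection{}\label{top} Fix $i$ and put $V_1=\bigwedge^{\dim U_i}\Lie G$. The part of $V_{1,L}$ of largest slope is a line $Le_1$, the determinant of the positive part of $\Lie G_i$. Its reduced stabilizer is the parabolic subgroup opposite to $U_i$. So $u'\mapsto u'e_1$ is a homeomorphism from $U_i$ onto the orbit $U_ie_1$.

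On this orbit the coordinate along $e_1$ equals $1$. Hence every polynomial function on it is a linear form in some tensor power. Put $V=V_1^{\otimes N}$ and $e=e_1^{\otimes N}$, and let $W'\subset V_L$ be the span of the coefficients of $u_ie$. It suffices to show, for every $N$, that

(a) $Me\subset W'$.

Note that $W'$ is stable under $\g\t$, because $u$ is $\Phi$-fixed and $Le$ is stable.

\subsection{} We prove \S\ref{top}(a). The ring $A^\perf$ is a free $A$-module on the monomials $z^\a$ with all $\a_j\in\ZZ[1/p]\cap[0,1)$. Let $\pi:A^\perf\to A$ be the coefficient of $1$. It is compatible with the $L[[z]]$-linear map $\pi:\BB\to L[[z]]$ that keeps the terms with integral exponents.

Put $L_0=\k((t))$. Proposition \ref{poles} gives $\e\in R[[t]]^\times$ such that $s=\e h_ie$ is defined over $A^\perf((t))$ and
$$s_0:=\pi(s)\in\cv\otimes_{F_\k}L_0.$$
The tensor product here is not completed. As $g_i$ has entries in $L[[z]]$,
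$$g_is_0=\pi(g_is)=\pi(\e u_ie)\in W'[[z]].$$
Moreover $s_0(o)$ is a nonzero multiple of $e$.

Choose a finitely generated $F_\k$-algebra $B\subset L_0$ with $s_0\in\cv\otimes B$. Put
$$\cw=\{w\in\cv\otimes_{F_\k}B;\ g_iw\in W'[[z]]\}.$$
This submodule is saturated, since $A\otimes_\k B$ embeds in $L[[z]]$. It is mapped into itself by $\psi$, since $g_i\psi(w)=\g\t(g_iw)$. So it is generated by $\psi(\cw)$.

Let $\mathfrak n$ be a maximal ideal of $B$. Then $B/\mathfrak n$ is finite over $F_\k$, and $\cv\otimes B/\mathfrak n$ is a direct sum of copies of $\cv$. The image of $\cw$ in it is invariant. So the image of $\cw(o)$ in $V_x\otimes B/\mathfrak n$ is $M$-stable.

Now let $\ell$ be a $B$-linear form on $V_x\otimes B$ that kills $\cw(o)$. The function $m\mapsto\ell(ms_0(o))$ in $F_\k[M]\otimes B$ vanishes modulo every $\mathfrak n$, so it is zero. Thus $Me$ lies in the $L$-span of $\cw(o)$, which is contained in $W'$. This proves Theorem \ref{dense}.

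\section{The Tate-linear conjecture}

\subsection{}\label{alter} Let $Z\subset\cc$ be an irreducible closed subvariety and $\fZ$ a branch of $Z$ at $x$. The branch corresponds to a point of the normalization of an \'etale chart of $Z$. Choose a smooth alteration $Y$ of the component through this point \cite{dJ1}, and a point $o$ above it. By Zariski's subspace theorem, the ring of $\fZ$ embeds in $\ho_{Y,o}$. So if $u$ is as in \S\ref{family}, the ideal of $\fZ$ is $\{f\in\ho;\ f(u)=0\}$.

Let $H_\fZ$ be the product of the Zariski closures of the $u_i$. The next statement contains Theorem C.

\begin{cor}\label{hull}
$H_\fZ$ is a $\Phi$-subgroup normalized by $\g$. The subscheme $\fD_{H_\fZ}$ is the smallest linear subscheme containing $\fZ$, and it is a branch of a special subvariety.
\end{cor}

\begin{proof}
Let $W\subset V_x$ be as in Theorem \ref{dense}. Each factor of $H_\fZ$ is the reduction of a subgroup scheme normalized by $\g$. It is geometrically integral by \S\ref{rings}, so it is a smooth connected subgroup. The product is $\Phi$-stable because $\Phi(u)=u$.

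By Lemma \ref{points}(2), $\fZ\subset\fD_H$ if and only if $u\in\tH$, that is, if and only if $H_\fZ\subset H$. Finally, extend $V$ to a representation of $\cg$ and saturate $W$ to a subbundle. This gives a point of $\cc^{V,r}$ over $x$. By Proposition \ref{special}, the reduced completion at this point is $\fD_{H_\fZ}$.
\end{proof}

\subsection{} We deduce Theorem \ref{main}(1). If $\fZ$ is linear, then $\fZ=\fD_{H_\fZ}$. So $Z$ shares a branch with a special subvariety, and the two are equal.

Conversely, let $Z$ be the closure of the image of a component $Z'$ of $\cc^{V,n}$, and let $\fZ$ be any branch of $Z$. Choose $Y$ so that its generic point lifts to the generic point of $Z'$, and assume that $n$ divides $r$. The subbundle at the generic point extends to a saturated invariant submodule $\cw\subset\cv$. By \S\ref{invariant}, $\iota$ identifies $\cw$ with the constant submodule $\cw(o)$, and $u$ stabilizes $\cw(o)$.

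By Proposition \ref{special}, $\Theta(u)$ therefore lifts to a map $\Spec R\to\cc^{V,n}$ that sends the generic point to the generic point of $Z'$. So its closed point lies in $Z'$. The reduced completion of $\cc^{V,n}$ there is linear, hence irreducible of dimension $\dim Z$. It contains $\fZ$, so it equals $\fZ$.

\section{Rigidity}

\subsection{}\label{log} From now on we assume $(\dagger)$. Put $\xi=d\l(1)\in\Lie\bG_L$ and define
$$\lg:U\to\fu,\qquad\lg(u)=\Ad(u^{-1})\xi-\xi.$$
This map commutes with $\Phi$ and with $T$. Its differential at $1$ is $[\xi,\cdot\,]$, which is invertible by $(\dagger)$. A homogeneous map of positively graded affine spaces with invertible differential is an isomorphism. So $\lg$ is an isomorphism of varieties, and it maps each $\Phi$-subgroup onto its Lie algebra.

Let $U^{\ge a}$ and $U^{>a}$ be the normal subgroups of $U$ with Lie algebras $\bigoplus_{a'\ge a}\fu_{a'}$ and $\bigoplus_{a'>a}\fu_{a'}$. The quotient $U^{\ge a}/U^{>a}$ is central in $U/U^{>a}$. In the same way, $\lg$ identifies the variety $U/U^{>a}$ with $\bigoplus_{a'\le a}\fu_{a'}$, and the group $U^{\ge a}/U^{>a}$ with $\fu_a$.

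For $y\in\fu$ and $f$ in the maximal ideal of $R$, put
$$[y;f]=\sum_{n\in\ZZ}\Phi^n(y)f^{q^n}\in\tilde\fu(R).$$
If $y_1,\dots,y_d$ is a basis of $\Lie H$, then the $[y_j;z_j]$ are linearly independent over $\BB$, as the coefficient of $z_1\cdots z_d$ in their wedge product shows. Their $E$-span is thus Zariski dense in $\Lie H$. Hence:

(a) \emph{For every $\Phi$-subgroup $H$, the functor $\tH$ is Zariski dense in $H$.}

\subsection{}\label{action} We record three properties of the functions on $\fD$.

(a) If $f\in\ho$ is defined over $\k$, then $f(\t u)=f(u)^Q$. On $\tU(R)$ we have $\t(u)=\g^{-1}u\g$.

(b) By \S\ref{ST}, an element $u\in\tU(R)$ acts by left multiplication on the formal scheme $\fD$ over $R$. So for $f\in\ho$, the function $u'\mapsto f(uu')$ is given by an element of $R\hot\ho$. Also $f(u)$ depends continuously on $u$.

(c) Let $\cj$ be the kernel of a homomorphism $\ho\to R$. By Chevalley's lemma on decreasing chains of ideals, $R$ induces the $\fm$-adic topology on $\ho/\cj$. So $R'\hot(\ho/\cj)\to R'\hot R$ is injective.

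\begin{prop}\label{rigid}
Let $H$ be a $\Phi$-subgroup normalized by $\g$. Let $u\in\tH(R)$ be such that each $u_i$ is Zariski dense in $H_i$. Let $\fZ\subset\fD$ be defined by $\cj=\{f\in\ho;\ f(u)=0\}$. If $\fZ$ is stable under $\l(\Gamma)$ for a small open subgroup $\Gamma\subset O_S^\times$, then $\fZ=\fD_H$.
\end{prop}

The proof takes the rest of this section. Let $\tZ\subset\tH$ be the inverse image of $\fZ$, and put
$$\Sigma(R')=\{w\in\tH(R');\ wu\in\tZ(R'\hot R)\}.$$
By (b) and (c), every $w\in\Sigma$ satisfies $w\tZ\subset\tZ$ after any base change. So $\Sigma$ is a functor of closed submonoids of $\tH$. As $1\in\tZ$, it suffices to show that $\Sigma=\tH$.

Write $\fh=\Lie H$, $\fh_a=\fh\cap\fu_a$ and $H^{>a}=H\cap U^{>a}$. We use descending induction on $a$ and assume that $\tH^{>a}\subset\Sigma$. Since $H^{>a}$ is normal in $H$, the functor $\tZ$ is then stable under $\tH^{>a}$ on both sides. Put
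$$\Sigma_a=\{c\in\tilde\fh_a;\ \lg^{-1}(c)\in\Sigma\}.$$
This is a closed submonoid of a group killed by $p$, hence a subgroup. We must show that $\Sigma_a=\tilde\fh_a$.

\subsection{}\label{step1} Let $c=\pr_a\lg(u)$ be the component in $\fh_a$. We first show that

(a) \emph{$\theta c\in\Sigma_a(R)$ for all $\theta\in F_S$.}

Let $n$ tend to infinity through factorials, so that $\g_0^n\to1$. Put
$$\e_n=t^{ran},\qquad\delta_n=\l(1+\e_n\theta),\qquad c_n=u^{-1}\delta_nu\delta_n^{-1}.$$
For large $n$ we have $uc_n\in\tZ$ by hypothesis. Expanding in $\e_n$ gives
$$\lg(c_n)=\e_n[\xi,\theta\lg(u)]+\e_n^2\sum_j\chi_j(\e_n)\phi_j(u).$$
The sum is finite, the $\phi_j:H\to\fh$ are morphisms, and the $\chi_j$ are rational functions regular at $0$. Neither depends on $n$.

Now $\t^{-n}(c_n)=\g^nc_n\g^{-n}$, and $\g^n$ acts on $\fu_{a'}$ as $t^{-ra'n}\g_0^n$. So the components of $\lg(\t^{-n}c_n)$ with $a'<a$ tend to $0$, and the component with $a'=a$ tends to $[\xi,\theta c]$. Let $w_n\in\tH(R)$ be obtained by deleting the components with $a'>a$. Then
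$$w_n\to w:=\lg^{-1}([\xi,\theta c]),\qquad u\,\t^n(w_n)\in uc_n\tH^{>a}\subset\tZ.$$

Choose generators $\mathbf s=(s_1,\dots,s_l)$ of $\fm$ defined over $\k$, and put $\eta=\mathbf s(w)\in R^l$. Let $f\in\cj$. By \S\ref{action}(b), there is a power series $\Psi$ over $R$ with $f(uu')=\Psi(\mathbf s(u'))$. Thus $\Psi(\mathbf s(w_n)^{Q^n})=0$.

Fix $j$. For large $n$ we have $\mathbf s(w_n)\equiv\eta$ modulo $I_j$, and the finitely many coefficients of $\eta$ of degree less than $j$ lie in $\FF_{Q^n}$. Hence
\[\tag{b}\Psi(\eta(z^{Q^n}))\in I_{jQ^n}\qquad\text{for all large }n.\]

In a second set of variables $z'$, write $\Psi(\eta(z'))=\sum_\b\Psi_\b(z)z'^\b$. The exponents $\b$ lie in the monoid generated by the exponents of $\eta$, which has finitely many elements of bounded degree. Suppose that the series is nonzero. Then there is a unique exponent $\b_0$ of least degree with $\Psi_{\b_0}\ne0$, and a gap separates its degree from the next one. For large $n$, the lowest degree in $\Psi(\eta(z^{Q^n}))$ is therefore $Q^n|\b_0|$ plus a constant. This contradicts (b) for $j>|\b_0|$.

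So $u(z)w(z')\in\tZ$. As $w$ is central modulo $H^{>a}$, also $w(z')u(z)\in\tZ$, that is, $w\in\Sigma$. On $\fh_a$ the operator $[\xi,\cdot\,]$ is multiplication by a unit of $F_S$, so (a) follows.

\subsection{} Next we separate the terms of $c=\sum_\a y_\a z^\a$. Fix $\b\ne0$ and $\theta\in F_S$. For $N\ge1$, the element
$$(-1)^d\sum_{\zeta\in(\FF_{q^N}^\times)^d}\mathrm{Tr}_{\FF_{q^N}/\FF_q}(\zeta^{-\b})\,\theta c(\zeta z)=\sum_\a n_N(\a)\,\theta y_\a z^\a$$
lies in $\Sigma_a(R)$, by \S\ref{step1}(a) and functoriality. Here $n_N(\a)$ is the number of $j\in\ZZ/N$ with $\a\equiv q^j\b$ modulo $q^N-1$.

Fix $\a$, clear the denominators of $\a$ and $\b$, and represent $j$ with $|j|\le N/2$. Move $q^{|j|}$ to the side where it has a nonnegative exponent. For large $N$ both sides of the congruence then have entries less than $q^N-1$, so it is an equality. Thus $n_N(\a)$ is eventually $1$ if $\a\in q^\ZZ\b$, and eventually $0$ otherwise. Since $\Sigma_a$ is closed,
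$$[\theta y_\b;z^\b]\in\Sigma_a(R).$$

Let $R_0=k[[z_0^{1/p^\infty}]]$. The map $R_0\to R$ given by $z_0\mapsto z^\b$ remains injective after applying $\hot R$. Hence $\theta y_\b$ belongs to
$$\mathfrak s=\{y\in\fh_a;\ [y;z_0]\in\Sigma_a(R_0)\}.$$
This is a closed subgroup of $\fh_a$. It is a $k$-subspace, because $[\zeta y;z_0]=[y;\zeta z_0]$ for $\zeta\in k$. So it contains the span of the $y_\b$ over $F_S\otimes_EL=\prod_iL$. As each $\lg(u_i)$ is Zariski dense in $\Lie H_i$, this span is $\fh_a$.

By functoriality, $\Sigma_a(R')$ contains every $[y;f]$ with $y\in\fh_a$. Every element of $\tilde\fh_a(R')$ is a convergent sum of such series, one for each orbit of $q^\ZZ$ on the exponents. So $\Sigma_a=\tilde\fh_a$, and Proposition \ref{rigid} is proved.

\subsection{} Theorem \ref{main}(2) follows. Apply Proposition \ref{rigid} to the element $u$ and the group $H_\fZ$ of \S\ref{alter}. It shows that the branch $\fZ$ is linear, so $Z$ is special by part (1).

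\section{Ax--Lindemann theorem}

\subsection{}\label{Delta} We need the fact that right translation by $\tU$ is algebraic in the base point. Let $\Spec B$ be \'etale over $\Sht$, or let $B=\co$. Let $A$ be a perfect $B$-algebra, with an isomorphism $h$ from the constant local shtuka to the local shtuka over $A$.

Over $A\otimes\ho/\fm^j$, modify this shtuka along $S$ by $hg$, where $g$ is the universal coset of \S\ref{ST}. The result is an infinitesimal deformation of the given $A$-point, so it factors through $\Spec B$. We obtain a homomorphism
$$\Delta:B\to A\hot\ho=\varprojlim_jA\otimes\ho/\fm^j.$$
It has two properties, by construction.

(a) At a $k$-point of $\Spec A$, the isomorphism $h$ identifies the completion of $\Sht$ with $\fD$, and $\Delta(f)$ specializes to the expansion of $f$.

(b) Let $B=\co$, and suppose that a map $A\to R$ induces the point $\Theta(u)$ with the isomorphism $h$ of Lemma \ref{points}. Then the value of $\Delta(f)$ at $u'\in\tU(R)$ is $f(uu')$.

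\subsection{} We turn to Theorem \ref{main}(3). Let $\cj\subset\ho$ be the prime ideal of $\fD_H$ and put $\mathfrak p=\cj\cap\co$. The ring $\co/\mathfrak p$ is an excellent henselian domain, so $\mathfrak p\ho$ is prime. It defines a branch $\fZ$ of the Zariski closure $Z$ of $\fD_H$. Let $\tZ\subset\tU$ be the inverse image of $\fZ$. We claim that

(a) $\tZ\tH\subset\tZ$.

Apply \S\ref{Delta} to $A=(\co/\mathfrak p)^\perf$, and let $f\in\mathfrak p$. A generic member $u$ of $\tH$ embeds both $A$ and $\ho/\cj$ in $R$. The value of $\Delta(f)$ at $(u(z),u(z'))$ is $f(u(z)u(z'))=0$. By \S\ref{action}(c), $\Delta(f)$ vanishes in $A\hot(\ho/\cj)$. This gives (a), by \S\ref{Delta}(b).

Enlarge $\k$ so that $\mathfrak p$ is generated by functions defined over $\k$. By \S\ref{action}(a), $\tZ$ is then normalized by $\g$. So (a) holds for all the conjugates $\g^nH\g^{-n}$, $n\in\ZZ$. Let $H'$ be the group they generate. It is a $\Phi$-subgroup normalized by $\g$, hence by $T$. It is the image of the product map from finitely many of the conjugates, say $H^{(1)},\dots,H^{(m)}$.

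The set of products $\tH^{(1)}\cdots\tH^{(m)}$ is directed, lies in $\tZ$, and is normalized by $\l(F_S^\times)$. By \S\ref{log}(a), it is Zariski dense in $H'$. Proposition \ref{rigid}, applied to a generic member, gives
$$\fD_H\subset\fD_{H'}\subset\fZ.$$
Thus $\mathfrak p$ is also the ideal of the functions in $\co$ that vanish on $\fD_{H'}$.

The group $T(F)\cap J_b^0$ preserves $\fD_{H'}$ and acts on $\co$ by \S\ref{ST}(a). So it preserves $\mathfrak p$, and hence $\fZ$. By continuity and \S\ref{ST}(b), $\fZ$ is stable under an open subgroup of $T(F_S)$. Therefore $Z$ is special, by Theorem \ref{main}(2).

\subsection{} It remains to prove Theorem \ref{main}(4). By parts (1) and (3), a $k$-point lies on a positive-dimensional special subvariety of $Z$ if and only if the completion of $Z$ at that point contains $\fD_H$ for some $H\ne1$.

Let $J'$ be the group of $F_S$-linear automorphisms of the isocrystal $\fu$. It is a product of general linear groups over division algebras. The $F_S$-stable subisocrystals of $\fu$ form a compact space, which is a finite disjoint union of homogeneous spaces for $J'$. By \S\ref{log}, the nontrivial $\Phi$-subgroups correspond to the nonzero $\fh$ in this space for which $\lg^{-1}(\fh)$ is a group. This is a closed condition, so they form a compact space $\mathcal P$.

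Let $H\in\mathcal P$, $u\in\tH(R)$ and $j>0$. Applying elements of $J'$ close to $1$ to $\lg(u)$, we find:

(a) \emph{for every $H_1\in\mathcal P$ close to $H$, there is $u_1\in\tH_1(R)$ with $\Theta(u_1)\equiv\Theta(u)$ modulo $I_j$.}

Take an affine \'etale chart $\Spec B$ of $\Sht$ in which $Z$ is closed, with ideal $\mathfrak a$. Let $\Spec A$ be the $J_b^0$-torsor of \S\ref{leaf}(a) over $(B/\mathfrak a)^\perf$. For $f\in\mathfrak a$ and $u\in\tU(R)$, the value $\Delta(f)(u)$ is a series in $z$ with coefficients in $A$.

Consider the pairs $(y,H)\in\Spec A\times\mathcal P$ such that these coefficients vanish at $y$ for all $f\in\mathfrak a$ and all $u\in\tH$. By (a), they form a closed set. Its image in $\Spec B/\mathfrak a$ is closed, because $\mathcal P$ is compact and $A$ is integral over $B/\mathfrak a$. By \S\ref{Delta}(a), the $k$-points of this image are exactly the points in question.

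\appendix

\section{Bounded poles}

\subsection{} We use the notation of Section 3 and do not assume $(\dagger)$.

\begin{prop}\label{poles}
After shrinking $Y$ around $o$, the following holds for all $i$ and $N$. There is $\e\in R[[t]]^\times$ such that $s=\e h_ie$ is defined over $A^\perf((t))$ and $\pi(s)\in\cv\otimes_{F_\k}L_0$.
\end{prop}

Fix $i$ and first take $N=1$. We normalize $e$ to be a primitive integral vector with $\g\t(e)=t^me$, where $m\in\ZZ$. Over an affine neighborhood of $S$ in $X$, write the vector bundle $\cv$ as a direct summand of a free module. This gives coordinates on $\cv$.

Let $K$ be the fraction field of $A$. By \S\ref{leaf}(a), $h$ is defined over the perfection of the strict henselization of $A$ at $o$, which we embed in $\bar K$. The vector $s'=h_ie$ satisfies $\psi(s')=t^ms'$. In coordinates,
$$\t(s')=Ps',$$
where $P$ is $t^m$ times the inverse of the linearization of $\psi$, extended by zero. The entries of $P$ lie in $A\otimes_\k F_\k$. So their Laurent coefficients lie in a finite subset of $A$.

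\begin{lem}\label{bound}
Let $|\cdot|$ be a non-archimedean absolute value on $\bar K$. Let $c\in\bar K[[t]]^\times$, and let $s$ be a vector over $\bar K[[t]]$ with $\t(s)=cPs$. If the Laurent coefficients of $cP$ are bounded by $C\ge1$, then so are those of $s$.
\end{lem}

\begin{proof}
We have $\t^n(s)=P_ns$ with $P_n=\t^{n-1}(cP)\cdots\t(cP)\,cP$. The Laurent coefficients of $P_n$ are bounded by $C^{Q^n}$. All slopes of $t^m\psi^{-1}$ are nonnegative, so its powers are $t$-adically bounded. Hence the $P_n$ have poles at $t=0$ of order at most some $l$ independent of $n$. Writing $s=\sum_js_jt^j$, we get
$$|s_j|^{Q^n}\le C^{Q^n}\max_{j'\le j+l}|s_{j'}|.$$
Take $Q^n$-th roots and let $n\to\infty$.
\end{proof}

\subsection{} Apply the lemma with $c=1$ and $C=1$ to the absolute values above the prime divisors of $\Spec A$. It shows that the Laurent coefficients of $s'$ are integral over $A$.

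The solutions of $\psi(s')=t^ms'$ form a line over $L_0$. So the automorphisms of $\bar K/K$ multiply $s'$ by elements of $\k[[t]]^\times$. As $e$ is primitive, some coordinate $\rho=\rho_0+\rho_1t+\cdots$ of $s'$ has $\rho_0$ invertible at $o$. Then $\rho_0^{Q-1}\in A^\perf$, and we shrink $Y$ so that it becomes a unit. Now $s'/\rho$ and $c=\rho/\t(\rho)$ have coefficients that are invariant and integral over $A$. They are therefore defined over $A^\perf[[t]]$, and
$$\t(s'/\rho)=cP\,(s'/\rho).$$

Fix a normal projective compactification of $\Spec A$, and consider the finitely many absolute values given by its boundary divisors. Write $c=c_0\prod_{n\ge1}(1+c_nt^n)$. Choose $m_n$ so large that $|c_n|^{Q^{-m_n}}\le2^{2^{-n}}$ for all these absolute values. Put
$$f=\prod_{n\ge1}\prod_{j=1}^{m_n}\t^{-j}(1+c_nt^n)^{-1},\qquad s=fs'/\rho.$$
Then $\t(s)=c'Ps$, where
$$c'=c\,\t(f)/f=c_0\prod_{n\ge1}\bigl(1+c_n^{Q^{-m_n}}t^n\bigr)$$
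has bounded coefficients. By Lemma \ref{bound}, the Laurent coefficients of $s$ are bounded along the boundary. The same is then true of $s^{\otimes N}$, which we take as $s$ for general $N$.

\subsection{} Finally we check that $\pi$ preserves boundedness. Let $\pi_1$ be its restriction to $A^{1/p}$. For each boundary divisor, the valuation ring of $K^{1/p}$ is finite over that of $K$. So $|\pi_1(y)|\le C_1|y|$ for some constant $C_1\ge1$. On $A^{1/p^n}$, the map $\pi$ is the composite of $\pi_1$ and its Frobenius twists. Its norm is thus at most $C_1^{1+1/p+1/p^2+\cdots}\le C_1^2$.

Hence the Laurent coefficients of $\pi(s)$ are elements of $A$ with bounded poles along the boundary. They lie in a finite-dimensional $\k$-space. So the coordinates of $\pi(s)$ lie in $A\otimes_\k L_0$. Since $\pi$ is $A((t))$-linear, it preserves the direct summand $\cv$. This proves Proposition \ref{poles}.

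\end{document}
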